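\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\e}{\operatorname{e}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\title{A two-point Montgomery--Vaughan inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be multiplicative functions of modulus at most $1$, and let
$\alpha$ be irrational and not a Liouville number. We prove that
\[
 \sum_{n\le N}f(n)g(n+h)\e(n\alpha)\ll_{\alpha,\eps}\frac N{(\log N)^{1-\eps}},
\]
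uniformly in $f$, $g$ and $0<|h|\le N$. The exponent $1$ is best possible.
The bound holds at every scale and assumes nothing further about $f$ and $g$.
We also treat polynomial phases and divisor-bounded coefficients, and we show
that the folklore bound $N/\log N+N/\sqrt q$, which holds for one
multiplicative function, is false for two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Previous results in the literature}

Write $\e(t)=\exp(2\pi it)$ and $L=\log N$, where $N\ge3$, and let
$\mathcal B_1$ be the class of multiplicative functions of modulus at most $1$.
Our Diophantine hypothesis is
\begin{equation}\label{eq:hyp}
 (a,q)=1,\qquad |\alpha-a/q|\le q^{-2},\qquad 2\le R\le q\le N^d/R,
\end{equation}
where $d$ is the degree of the phase. For the moment $d=1$.

Daboussi showed that $\sum_{n\le N}f(n)\e(n\alpha)=o(N)$ for every
$f\in\mathcal B_1$ and every irrational $\alpha$; see \cite{DD}. Montgomery and
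Vaughan \cite{MV} found the true order on the minor arcs. They bounded the sum
by $O(N/L+NR^{-1/2}(\log R)^{3/2})$ and showed that the term $N/L$ is needed.
The logarithm in the second term was recently removed by Robles \cite{Robles},
who obtained
\begin{equation}\label{eq:one}
 \sum_{n\le N}f(n)\e(n\alpha)\ll\frac NL+\frac N{\sqrt R}.
\end{equation}
This settles a folklore conjecture recorded in \cite{GL}, which was proved
independently by Gou \cite{Gou}. Polynomial phases are studied in \cite{BBK}.

These results rest on the bilinear structure of $f(n)$, which a product
$f(n)g(n+h)$ does not have. Tao \cite{Tao} proved the two-point Chowla and
Elliott conjectures with logarithmic weights. Frantzikinakis and Host \cite{FH}
showed that products of shifts of fixed functions in $\mathcal B_1$ are
orthogonal to $\e(n\alpha)$ for irrational $\alpha$, again with logarithmic
weights and without a rate. For the logarithmic two-point correlations of the
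Liouville function, Helfgott and Radziwi\l\l\ \cite{HR} saved a factor
$(\log L)^{1/2}$, and Pilatte \cite{Pil} saved a small power of $L$. The
preprint \cite{O1} removes the logarithmic weights. It saves a power of $L$ for
the Liouville function, and gives $o(N)$ for general $f$ and $g$ when one of
them is nonpretentious. We know of no earlier estimate for arbitrary $f$ and $g$
in which the power of $L$ is optimal.

\subsection{New results}

We extend multiplicative functions to $\Z$ by $g(-n)=g(n)$ and $g(0)=0$, and we
put $\Theta_h=|h|/\varphi(|h|)$. The first theorem shows that the exponent of
$L$ in \eqref{eq:one} survives the insertion of a second, shifted,
multiplicative function.

\begin{theorem}\label{thm:main}
Let $\eps>0$, $f,g\in\mathcal B_1$ and $0<|h|\le N$, and assume \eqref{eq:hyp}
with $d=1$. Then
\begin{equation}\label{eq:main}
 \sum_{n\le N}f(n)g(n+h)\e(n\alpha)\ll_\eps\Theta_h^{C}\,
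 \frac N{(\log R)^{1-\eps}},
\end{equation}
where $C$ depends only on $\eps$. In particular, if $\alpha$ is irrational and
not a Liouville number, the sum is $O_{\alpha,\eps}(N/L^{1-\eps})$.
\end{theorem}

The second assertion follows from the first. Indeed $\Theta_h\ll\log(2L)$, and
for such $\alpha$ Dirichlet's theorem allows $R=N^c$, with $c=c(\alpha)>0$, for
all large $N$. The choice $h=-N$ gives the same bounds for
$\sum_{n<N}f(n)g(N-n)\e(n\alpha)$.

For $A\ge1$ and $\kappa>0$, let $\DD_{A,\kappa}$ be the class of multiplicative
$f$ such that
\begin{equation}\label{eq:class}
 |f(n)|\le\tau(n)^A\quad(n\ge1),\qquad
 \sum_{y<p\le z}\frac{|f(p)|}p\le\kappa\log\frac{\log z}{\log y}+A
 \quad(2\le y\le z).
\end{equation}
Up to a power of $\Theta_h$, the trivial bound for a two-point sum in this class
is $NL^{2\kappa-2}$.

\begin{theorem}\label{thm:general}
Let $\eps>0$, $f,g\in\DD_{A,\kappa}$ and $0<|h|\le N$. Let $\psi$ be a real
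polynomial of degree $d\ge1$ whose leading coefficient $\alpha$ satisfies
\eqref{eq:hyp}. Then
\begin{equation}\label{eq:general}
 \sum_{n\le N}f(n)g(n+h)\e(\psi(n))\ll_{A,\kappa,d,\eps}
 \frac{NL^{2\kappa-2+\eps}}{(\log R)^\kappa}.
\end{equation}
In particular, the sum is $O(NL^{\kappa-2+\eps})$ if $\alpha$ is a fixed
irrational number that is not a Liouville number.
\end{theorem}

The exponent $1$ in Theorem~\ref{thm:main} is best possible, and so is the
exponent $\kappa-2$ in Theorem~\ref{thm:general} for every $\kappa\ge1$. We do
not remove the loss $L^\eps$, and we do not expect the dependence on $R$ to be
optimal when $R$ is small. However, \eqref{eq:one} cannot hold for two
functions, since the sum can be as large as $NR^{-1/3}$. These examples are in
Section~\ref{sec:sharp}. Section~\ref{sec:apps} applies
Theorem~\ref{thm:general} to pairs of sums of two squares and to automorphic
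coefficients.

Both theorems come from an estimate for quadrilinear forms with arbitrary
coefficients.

\begin{theorem}\label{thm:quad}
Let $d,J\ge1$ and $0<\eta<1$, and put $j=\lceil(16J+56)/\eta\rceil$. Let $\psi$
and $h$ be as in Theorem~\ref{thm:general}, with $R\le N$, and put $\ell=\log R$
and $Q_0=\exp(\ell^\eta)$. Let
\[
 \QQ\subset(Q_0,Q],\qquad\PP\subset(Q^{4j},P],\qquad\MM\subset(W,R^{1/4}]
\]
be sets of primes not dividing $h$, and suppose that
\begin{equation}\label{eq:ranges}
 \sum_{p\in\QQ}\frac1p\ge1,\qquad\log W\ge\ell^{3\eta}(\log P)^2.
\end{equation}
Let $\mathcal S$ be the set of products of one prime of $\PP$ and $j$ distinct
primes of $\QQ$. Then, for every interval $\mathcal I\subset[-2N,2N]$ and all
sequences $a_1,\dots,a_4$ of modulus at most $1$,
\begin{equation}\label{eq:quad}
 \sum_{\substack{m\in\MM,\ b\in\mathcal S,\ n,r\in\Z\\ mn-br=h,\ mn\in\mathcal I}}
 a_1(m)a_2(n)a_3(b)a_4(r)\e(\psi(mn))\ll_{d,J,\eta}\frac N{\ell^J}.
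\end{equation}
\end{theorem}

\subsection{Outline of the proofs}

The Cauchy--Schwarz inequality in $r$ turns \eqref{eq:quad} into a sum over the
solutions of $bmn'-b'm'n=h(b-b')$. We multiply this equation by an auxiliary
product $D$ of many primes of $\QQ$. With $G=Db$ and $G'=Db'$, it becomes
\begin{equation}\label{eq:det}
 Gm\,n'-G'm'\,n=h(G-G').
\end{equation}
This defines a graph on the vectors $(Gm,n)$. Its degree $Y$ is a large power of
$\ell$, because $b$ can be chosen inside $G$ in many ways, while its balls grow
only polynomially. A high trace therefore controls the sum.

The passage to a determinant equation, the padding by $D$, and the use of a
Diophantine condition to separate neighbours are taken from
\cite[Section~3]{O2}. There they lead to an untwisted bilinear estimate for
$h=1$, with auxiliary primes below $\exp(2L^{1/5})$. The use of dilations and of
high traces in such problems goes back to \cite{Tao}, \cite{HR} and \cite{Pil}.

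Our treatment of the trace is different, and it uses no result from those
papers. The shear $n\mapsto n+tGm$ is an exact automorphism of the graph, and it
remains one after the vertices of large degree are deleted. Summing a closed
walk over $t$ gives a Weyl sum. Its leading coefficient is $\alpha$ times a value
of a rational binary form attached to the walk, and the sum cancels unless this
form vanishes identically. If it does vanish, we reduce it modulo the primes of
$\PP$ met by the walk. A prime that is met only once leaves at most $d$ choices
for the next step, and a return to a given prime can be made in at most one way.
Thus a fixed proportion of the steps are nearly forced, and we save a power of
$Y$.

The walks have length about $\log P$, so the forms have height about
$\exp((\log P)^2)$. This explains \eqref{eq:ranges}, which restricts us to primes
below roughly $\exp(\sqrt\ell)$. A proportion of about $\ell^{-1/2}$ of the
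integers have no such prime factors. But Theorem~\ref{thm:quad} needs small
primes in only one of $n$ and $n+h$, so the pairs that escape it have density
about $\ell^{-1}$. This matches the lower bound.

\subsection{Notation}

The letter $p$ is reserved for primes, $\tau$ is the divisor function, and
$\|x\|$ is the distance from the real number $x$ to $\Z$. The constants implied
in a proof may depend on the parameters indicated in the statement being proved.
We write $\QQ_u$ for the set of products of $u$ distinct primes of $\QQ$.

\subsection{Organization of the paper}

The quoted results and two elementary lemmas are in Section~\ref{sec:lemmas}.
The trace argument occupies Section~\ref{sec:graph}. The three theorems and the
applications are proved in Section~\ref{sec:proofs}. Section~\ref{sec:sharp}
contains the examples, and Section~\ref{sec:end} lists what remains open.

\section{Technical lemmas}\label{sec:lemmas}

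\subsection{Imported estimates}

We need two forms of Weyl's inequality, which follow from
\cite[Lemmas~4.4 and~4.5]{GT}.

\begin{proposition}\label{prop:weyl}
For each $d\ge1$ there is $c_d\ge1$ with the following property. Let
$0<\delta<1/2$ and $X\ge\delta^{-c_d}$, and let $\mathcal J$ be an interval of at
most $X$ integers. Let $\phi$ be a real polynomial of degree at most $d$, and let
$\beta$ be its coefficient of degree $d$.
\begin{enumerate}
\item[(i)] If $|\sum_{x\in\mathcal J}\e(\phi(x))|\ge\delta X$, then
$\|s\beta\|\le\delta^{-c_d}X^{-d}$ for some integer $1\le s\le\delta^{-c_d}$.
\item[(ii)] If $0<\gamma\le\delta^{c_d}$, and $\|\phi(x)\|\le\gamma$ for at least
$\delta X$ values $x\in\mathcal J$, then
$\|s\beta\|\le\gamma\delta^{-c_d}X^{-d}$ for some integer $1\le s\le\delta^{-c_d}$.
\end{enumerate}
\end{proposition}

The next bound is Henriot's uniform version \cite{Hen} of the Nair--Tenenbaum
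theorem, applied to the polynomial $x(x+h)$ on dyadic subintervals of
$(\sqrt N,N]$. The terms $n\le\sqrt N$ are negligible.

\begin{proposition}\label{prop:sieve}
Let $F_1,F_2$ be multiplicative, with $0\le F_i(n)\le\tau(n)^A$, and let
$0<|h|\le N$. Then
\[
 \sum_{n\le N}F_1(n)F_2(n+h)\ll_A\Theta_h^{O_A(1)}\frac N{L^2}
 \exp\bigg(\sum_{p\le N}\frac{F_1(p)+F_2(p)}p\bigg).
\]
\end{proposition}

\subsection{Binary forms}

The hypothesis \eqref{eq:hyp} enters only through the following lemma.

\begin{lemma}\label{lem:forms}
Assume \eqref{eq:hyp}. Let $H\ge2d+2$, $TX^2\ge N$ and $H^C\le\min\{R,X,T\}$,
where $C$ is sufficiently large in terms of $d$. Then there are at most $X^2/H$
integer pairs $(U,\xi)\in[1,X]\times[0,X]$ such that
\begin{equation}\label{eq:form}
 \|\alpha\,\Phi(U,\xi)\|\le HT^{-d}
\end{equation}
for some nonzero binary form $\Phi$ of degree $2d$ with integer coefficients of
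modulus at most $H$.
\end{lemma}

\begin{proof}
There are at most $H^{4d+2}$ forms. If the conclusion fails, one form $\Phi$
satisfies \eqref{eq:form} at $X^2H^{-4d-3}$ points or more. Choose an integer
$0\le u\le2d$ with $\Phi(1,u)\ne0$. The points lie on at most $HX$ lines
$\xi=uU+z$, so one line contains at least $XH^{-4d-4}$ of them. The polynomial
$\alpha\Phi(x,ux+z)$ has degree $2d$ and leading coefficient $\alpha\Phi(1,u)$.
Proposition~\ref{prop:weyl}(ii) therefore gives an integer
$1\le s\le H^{O_d(1)}$ with
\[
 \|s\alpha\|\le H^{O_d(1)}T^{-d}X^{-2d}\le H^{O_d(1)}N^{-d}.
\]
But for $1\le s\le R/2$ we have $\|s\alpha\|\ge1/q-s/q^2\ge R/(2N^d)$. This is a
contradiction when $C$ is large.
\end{proof}

\subsection{Lattices}

\begin{lemma}\label{lem:lattice}
Let $U\ge1$ and $(U,hn)=1$. Define $\xi\in[0,U)$ by $\xi n\equiv-h\pmod U$, and
put $\zeta=(h+\xi n)/U$. Then $(U,n)$ and $(\xi,\zeta)$ have determinant $h$ and
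form a basis of the lattice
\[
 \Lambda(U,n)=\{(U',n')\in\Z^2:h\mid Un'-U'n\}.
\]
If $Un'-U'n=hy$ with $y\in\Z$, then $(U',n')=x(U,n)+y(\xi,\zeta)$ for an integer
$x$. If in addition $(U',h)=1$, then $\Lambda(U',n')=\Lambda(U,n)$. Distinct
classes $n\bmod U$ give distinct $\xi$.
\end{lemma}

\begin{proof}
From $U'n\equiv-hy\equiv y\xi n\pmod U$ we get $U'=xU+y\xi$ with $x\in\Z$, and
then $n'=(hy+U'n)/U=xn+y\zeta$. The lattice depends only on the class of $n/U$
modulo $h$, which equals that of $n'/U'$. The remaining assertions are immediate.
\end{proof}

\section{Twisted sums over determinant graphs}\label{sec:graph}

In this section we assume the hypotheses of Theorem~\ref{thm:quad}, that $\PP$
and $\MM$ are nonempty, and that $\ell$ is large in terms of $d$, $J$ and $\eta$.
Put
\[
 K=\lfloor\ell^\eta\rfloor,\qquad c(x)=\e(\psi(x))\mathbf 1_{\mathcal I}(x).
\]
Fix $M\in[W,R^{1/4}]$, and fix $V$ such that the set
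\[
 \GG=\{pE:p\in\PP,\ E\in\QQ_{K+j}\}\cap(V,4V]
\]
is nonempty. Then $Q\le V\le P^K$. Define
\[
 k=2\lceil\log V\rceil,\qquad H=V^{(c_d+2d+1)k},\qquad
 T=\frac N{VM^2},\qquad X=8VM.
\]
By \eqref{eq:ranges} we have
$\log H\ll\ell^{2\eta}(\log P)^2\le\ell^{-\eta}\log W$. Since
$W\le M\le N^{1/4}$, it follows that for every fixed $C$
\begin{equation}\label{eq:sizes}
 H^C\le W\le\min\{R,X,T\},\qquad\max\{8,d\}\le k\le\ell.
\end{equation}

A \emph{vertex} is a triple $w=(G,m,n)$ with $G\in\GG$, $m\in\MM\cap(M,2M]$,
$n\in\Z$ and $(n,Gm)=1$. We write $p(w)$ for the prime of $\PP$ dividing $G$, and
we put $U=Gm$ and $\mathbf w=(U,n)$. Then $VM<U\le X$, and $\mathbf w$ determines
$w$. Let $\xi$ and $\zeta$ be attached to $\mathbf w$ as in
Lemma~\ref{lem:lattice}. Call $w$ \emph{inner} if $|n|\le2N/M$. There are
$O(N|\GG|)$ inner vertices, and $O(T)$ of them have a given pair $(U,\xi)$.

A graph on a set of vertices is \emph{admissible} if it has the following two
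properties.
\begin{itemize}
\item Adjacent vertices $(G,m,n)$ and $(G',m',n')$ satisfy \eqref{eq:det} and
$\gcd(G,G')\in\QQ_K$.
\item The shear $(G,m,n)\mapsto(G,m,n+Gm)$ is an automorphism.
\end{itemize}

\begin{proposition}\label{prop:graph}
Consider an admissible graph with all degrees at most $Y$, where
$\ell\le Y\le Q_0$. Let $|F(w)|\le1$, $|\theta(G,G')|\le1$ and
$\theta(G',G)=\overline{\theta(G,G')}$. Then
\begin{equation}\label{eq:graph}
 \sum_{w\sim w'}F(w)\overline{F(w')}\,\theta(G,G')\,c(mn')\overline{c(m'n)}
 \ll N|\GG|\,Y\bigg(\Big(\frac\ell Y\Big)^{1/4}+\frac1Q\bigg),
\end{equation}
where the sum is over ordered pairs of adjacent vertices.
\end{proposition}

Only pairs of inner vertices contribute to \eqref{eq:graph}, so the sum is finite.

\subsection{Exceptional vertices}

Call $w$ \emph{exceptional} if $(U,\xi)$ is one of the pairs counted in
Lemma~\ref{lem:forms}, or if
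\begin{equation}\label{eq:exc}
 \|uE\xi/U\|\le8Q^{-4j}
\end{equation}
for some divisor $E\in\QQ_{K-j}$ of $G$ and some integer $1\le u\le3Q^{2j}$. This
property depends only on $(U,\xi)$, so the shear preserves it.

\begin{lemma}\label{lem:few}
There are $O(N|\GG|/Q)$ exceptional inner vertices.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:forms} applies by \eqref{eq:sizes}, so the first alternative
accounts for $\ll TX^2/H\ll NV/H\le N/Q$ inner vertices. For the second, fix $G$,
$m$, $E$ and $u$. The reduced denominator of $uE/U$ is at least $m\ge Q^{4j}$.
Hence \eqref{eq:exc} holds for $O(UQ^{-4j})$ values of $\xi$. The number of pairs
$(E,u)$ is at most $3(K+j)^{2j}Q^{2j}\le Q^{3j}$. We thus obtain
$\ll|\GG|M\cdot XQ^{-j}\cdot T\ll N|\GG|/Q$ inner vertices.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $w',w''$ be neighbours of a nonexceptional vertex $w$ in an admissible graph.
Then $w'=w''$ in each of the following cases:
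\[
 \textup{(i)}\ \ p(w')=p(w'');\qquad\qquad
 \textup{(ii)}\ \ \mathbf w'\equiv\mathbf w''\pmod{p(w)}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:det} and Lemma~\ref{lem:lattice}, there is an integer $x$ with
\begin{equation}\label{eq:diff}
 \mathbf w'-\mathbf w''=x(U,n)-(G'-G'')(\xi,\zeta).
\end{equation}
Let $p=p(w')$ in case (i), and $p=p(w)$ in case (ii). We claim that $p$ divides
both $x$ and $G'-G''$. In case (i), $p$ divides $G'$, $G''$, $U'$ and $U''$ but
not $U$, and the claim follows from the first coordinate of \eqref{eq:diff}. In
case (ii) it holds because the determinant $h$ of the basis is prime to $p$.

Each of $G'$ and $G''$ contains $K$ of the $K+j$ primes of $\QQ$ that divide $G$.
So some $E\in\QQ_{K-j}$ divides $G$, $G'$ and $G''$, and we may write
$G'-G''=pEu$. One of these three numbers is divisible by $p$, whence
$V<pEQ^{2j}$ and $|u|\le3Q^{2j}$. Dividing the first coordinate of
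\eqref{eq:diff} by $pU$ gives
\[
 \Big|\frac xp-\frac{uE\xi}U\Big|\le\frac8p\le8Q^{-4j}.
\]
As $w$ is not exceptional, $u=0$. The integer $x/p$ then vanishes as well.
\end{proof}

\subsection{Closed walks}

Let $w_0,\dots,w_k$ be a walk in an admissible graph, with
$w_i=(G_i,m_i,n_i)$ and $U_i=G_im_i$. Let $(U,n)$, $(\xi,\zeta)$ be the basis
attached to $w_0$. By Lemma~\ref{lem:lattice} all the vertices of the walk have
the same lattice. Hence there are integers $x_i,y_i$ with
\[
 \mathbf w_i=x_i(U,n)+y_i(\xi,\zeta),\qquad x_iy_{i+1}-x_{i+1}y_i=G_i-G_{i+1}.
\]
It follows that
\[
 \Big|\frac{y_{i+1}}{U_{i+1}}-\frac{y_i}{U_i}\Big|
 =\frac{U|G_i-G_{i+1}|}{U_iU_{i+1}}\le\frac{24}M.
\]
Since $y_0=0$ and $|x_i|\le|y_i|+8$, we obtain
\begin{equation}\label{eq:ball}
 |x_i|,\ |y_i|\le200kV\qquad(0\le i\le k).
\end{equation}

Now suppose that $w_k=w_0$, and read the indices modulo $k$. Let $\lambda_i$ be
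the linear form $x_iX_1+y_iX_2$, so that $\lambda_i(U,\xi)=U_i$. To the walk we
attach the rational binary form
\begin{equation}\label{eq:Phi}
 \Phi=\sum_{i\bmod k}G_i^{-d}\,\lambda_i^d\,\big(\lambda_{i+1}^d-\lambda_{i-1}^d\big).
\end{equation}
We call the walk \emph{degenerate} if $\Phi$ is identically zero.

\begin{lemma}\label{lem:cancel}
If the closed walk is not degenerate and $w_0$ is not exceptional, then
\begin{equation}\label{eq:shear}
 \sum_{t\in\Z}\ \prod_{i\bmod k}c\big(m_i(n_{i+1}+tU_{i+1})\big)\,
 \overline{c\big(m_{i+1}(n_i+tU_i)\big)}
\end{equation}
has modulus at most $5TV^{-k}$. For every closed walk it has modulus at most $5T$.
\end{lemma}

\begin{proof}
The nonzero terms correspond to an interval of at most $4T+1\le5T$ integers $t$.
On this interval the summand is $\e(\phi(t))$, where $\phi$ has degree at most
$d$ and its coefficient of $t^d$ is
\[
 \alpha\sum_{i\bmod k}m_i^d\big(U_{i+1}^d-U_{i-1}^d\big)=\alpha\,\Phi(U,\xi).
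\]
Suppose that the sum exceeds $5TV^{-k}$ in modulus. By
Proposition~\ref{prop:weyl}(i) and \eqref{eq:sizes}, there is an integer
$1\le s\le V^{c_dk}$ with $\|s\alpha\Phi(U,\xi)\|\le V^{c_dk}T^{-d}$. The nonzero
form $s(G_1\cdots G_k)^d\Phi$ then satisfies \eqref{eq:form}. Its coefficients
are integers, and by \eqref{eq:ball} their modulus is at most
\[
 V^{c_dk}(4V)^{dk}\cdot2k(400kV)^{2d}\le H.
\]
Thus $w_0$ is exceptional, contrary to assumption.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose that an admissible graph has no exceptional vertices and that its degrees
are at most $Y$, where $Y\ge k$. Then at most $(3k^{1/4}Y^{3/4})^k$ degenerate
closed walks of length $k$ start at any given vertex.
\end{lemma}

\begin{proof}
Consider a degenerate walk and put $p_i=p(w_i)$. Call an index $0\le i<k$
\emph{single} if $p_i$ occurs only once among $p_0,\dots,p_{k-1}$. For such $i$,
multiply \eqref{eq:Phi} by $G_i^d$ and reduce modulo $p_i$. Every other term
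disappears, so that
\[
 \lambda_i^d\big(\lambda_{i+1}^d-\lambda_{i-1}^d\big)=0
 \quad\text{in }\mathbb F_{p_i}[X_1,X_2].
\]
None of the three linear forms vanishes modulo $p_i$, because the vectors
$\mathbf w$ are primitive. By unique factorization,
$\lambda_{i+1}\equiv\rho\lambda_{i-1}$ for some $\rho\in\mathbb F_{p_i}$ with
$\rho^d=1$. Therefore $\mathbf w_{i+1}\equiv\rho\,\mathbf w_{i-1}\pmod{p_i}$. By
Lemma~\ref{lem:sep}(ii), the vertices $w_{i-1}$ and $w_i$ leave at most $d$
possibilities for $w_{i+1}$.

We choose $w_1,\dots,w_{k-1}$ in turn and distinguish three kinds of steps.
\begin{enumerate}
\item[(a)] If $p_i\in\{p_0,\dots,p_{i-1}\}$, there are at most $k$ choices for
$w_i$, by Lemma~\ref{lem:sep}(i).
\item[(b)] Otherwise, if $i\ge2$ and $i-1$ is single, there are at most $d\le k$
choices.
\item[(c)] In all other cases there are at most $Y$ choices.
\end{enumerate}
If there are $s$ single indices, the number of steps of kind (a) or (b) is at
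least
\[
 \max\Big\{s-2,\frac{k-s}2\Big\}\ge\frac{k-2}3\ge\frac k4.
\]
There are at most $3^k$ sequences of kinds, and each accounts for at most
$Y^k(k/Y)^{k/4}$ walks.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Delete the exceptional vertices. The graph stays admissible, and by
Lemma~\ref{lem:few} the sum changes by $O(N|\GG|Y/Q)$. Give the edge from $w$ to
$w'$ the weight $\theta(G,G')c(mn')\overline{c(m'n)}$, and let $\mathsf A$ be the
resulting Hermitian matrix on the remaining inner vertices.

The trace of $\mathsf A^k$ is the total weight of the closed walks of length $k$
in the whole graph, since a walk that leaves the inner vertices has weight zero.
The shear acts freely on closed walks, and each orbit contains exactly one walk
with $0\le n_0<U_0$. The total weight of the orbit is \eqref{eq:shear} times a
factor of modulus at most $1$. There are at most $|\GG|MX$ starting vertices with
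$0\le n_0<U_0$, and at most $Y^k\le V^k$ walks from each.
Lemmas~\ref{lem:cancel} and~\ref{lem:count} now give
\begin{equation}\label{eq:trace}
 \operatorname{tr}\mathsf A^k\le|\GG|MX\cdot5T\big(1+(3k^{1/4}Y^{3/4})^k\big)
 \ll N|\GG|\,(3k^{1/4}Y^{3/4})^k.
\end{equation}

The sum to be estimated is $\langle\mathsf A\mathbf f,\mathbf f\rangle$, where
$\mathbf f$ is the vector with entries $\overline{F(w)}$. As $k$ is even, the
spectral theorem and H\"older's inequality give
\[
 |\langle\mathsf A\mathbf f,\mathbf f\rangle|^k
 \le\|\mathbf f\|_2^{2k-2}\,\|\mathsf A^{k/2}\mathbf f\|_2^2.
\]
By \eqref{eq:ball}, each row of $\mathsf A^{k/2}$ has at most $(401kV)^2$ nonzero
entries. The entries of $\mathbf f$ are bounded by $1$, so the Cauchy--Schwarz
inequality in each row gives
$\|\mathsf A^{k/2}\mathbf f\|_2^2\le(401kV)^2\operatorname{tr}\mathsf A^k$.
Finally $\|\mathbf f\|_2^2\ll N|\GG|$, $(401kV)^{2/k}\ll1$ and $k\le\ell$. Taking
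$k$th roots and using \eqref{eq:trace} proves \eqref{eq:graph}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:quad}}

If $\ell$ is bounded, the sum has $O(N)$ terms. We may therefore make the
assumptions of Section~\ref{sec:graph}. Divide the sum into $O(\ell^2)$ parts in
which $M<m\le2M$ and $B<b\le2B$, where $W\le M\le R^{1/4}$ and $B\le P^2$ is a
power of two. Note that $M\ge4B^2$. In one part $r$ takes $O(N/B)$ values. By the
Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:goal}
 \Sigma:=\sum_r\bigg|\sum_{mn-br=h}a_1(m)a_2(n)a_3(b)c(mn)\bigg|^2
 \ll NB\ell^{-2J-4}.
\end{equation}

\emph{The determinant equation.} We label the terms of the expanded square by the
solutions of
\begin{equation}\label{eq:pair}
 mn'-b'r=h,\qquad m'n-br=h.
\end{equation}
For fixed $b,b',m,m'$, these equations confine $r$ to one class modulo
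$[m,m']\le N^{1/2}$. Summing over the primes $m,m'$, we see that each pair $b,b'$
contributes $O(N/B)$. There are $O(B^2/Q_0)$ pairs with $(b,b')>1$, and together
they contribute $O(NB/Q_0)$.

If $(b,b')=1$, the existence of $r$ in \eqref{eq:pair} is equivalent to
\begin{equation}\label{eq:base}
 bm\,n'-b'm'\,n=h(b-b').
\end{equation}
In this case $(n,bm)=(n',b'm')=1$. Indeed, $(n,b)$ divides $(h,b)=1$, and
$m\mid n$ would give $m\mid h(b-b')$, which is impossible because $m\nmid h$ and
$0<|b-b'|<m$.

Define the \emph{base graph} on the triples $v=(b,m,n)$, with $b$ and $m$ in
their ranges and $(n,bm)=1$, by joining $v$ to $v'$ when $(b,b')=1$ and
\eqref{eq:base} holds. With $F(v)=a_1(m)\overline{a_2(n)}$ we have shown that
\begin{equation}\label{eq:basesum}
 \Sigma=\sum_{v\sim v'}F(v)\overline{F(v')}\,\overline{a_3(b)}a_3(b')\,
 c(mn')\overline{c(m'n)}+O(NB/Q_0).
\end{equation}
As before, only inner triples, those with $|n|\le2N/M$, contribute.

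\emph{Large degrees.} We claim that
\begin{equation}\label{eq:deg}
 \sum_{v\text{ inner}}\deg(v)^2\ll NB\ell^3.
\end{equation}
Fix $b$ and $m$, put $U=bm$, and let $\xi$ be as in Lemma~\ref{lem:lattice}. A
neighbour of $v$ is determined by $b'$ and the integer $x$ with
$b'm'=xU+(b-b')\xi$. Necessarily
\[
 0<x+(b-b')\xi/U\le4,\qquad\xi\equiv-xm\pmod{b'}.
\]
Split $[0,U)$ into $b$ intervals of length $m$. As $\xi$ runs over one of them,
the first condition allows at most five values of $x$. Hence, for given $b'$ and
$b''$, the number of choices of $\xi$ together with a pair of neighbours is at
most
\[
 25b\Big(\frac m{[b',b'']}+1\Big)\le\frac{50U}{[b',b'']}.
\]
Each $\xi$ corresponds to $O(N/(MU))$ inner triples, there are at most $BM$ pairs
$b,m$, and $\sum_{b',b''\le2B}1/[b',b'']\ll\ell^3$. This proves \eqref{eq:deg}.

Put $Z=\ell^{2J+7}$ and delete from the base graph all triples of degree greater
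than $Z$. By \eqref{eq:deg}, the sum in \eqref{eq:basesum} changes by
$O(NB\ell^3/Z)$. The map $(b,m,n)\mapsto(b,m,n+bm)$ is an automorphism of the
base graph. It preserves degrees, so it is also an automorphism of the pruned
graph.

\emph{Padding.} Let $\sigma_u=\sum_{D\in\QQ_u}1/D$. By \eqref{eq:ranges},
$K\sigma_K\ge(1-K/Q_0)\sigma_{K-1}\ge\sigma_{K-1}/2$. For every edge we therefore
have
\[
 0\le1-\frac1{\sigma_K}\sum_{\substack{D\in\QQ_K\\(D,bb'nn')=1}}\frac1D
 \le2K\big(\nu(v)+\nu(v')\big),\qquad
 \nu(v)=\sum_{\substack{p\in\QQ\\p\mid bn}}\frac1p.
\]
The sum of $\nu(v)$ over inner triples is $O(NB/Q_0)$. We may thus insert this
average over $D$ into the pruned sum, with an error $O(NBKZ/Q_0)$.

Split the range of $D$ into $O(\ell)$ intervals $(D_0,2D_0]$. For each of them,
put $V=D_0B$ and use the vertices of Section~\ref{sec:graph}. Join $(G,m,n)$ to
$(G',m',n')$ if $D=\gcd(G,G')$ lies in $\QQ_K\cap(D_0,2D_0]$ and the triples
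$(G/D,m,n)$ and $(G'/D,m',n')$ are adjacent in the pruned base graph. The edges
of this graph correspond exactly to the terms $(D,v,v')$ of our sum. The graph is
admissible, and its degrees are at most
\[
 Y=\Delta Z,\qquad\text{where}\quad\Delta=\binom{K+j}j\asymp\ell^{\eta j}.
\]
Since $\Delta\sigma_{K+j}\le\sigma_K\sigma_1^j$ and
$\sum_{p\le P}1/p\ll\log\ell$, we also have
\[
 \Delta|\GG|\le4V\Delta\sigma_{K+j}\sum_{p\in\PP}\frac1p\ll D_0B\sigma_K\ell.
\]
Apply Proposition~\ref{prop:graph} with $F(w)=a_1(m)\overline{a_2(n)}$ and, on
edges, $\theta(G,G')=(D_0/D)\,\overline{a_3(G/D)}\,a_3(G'/D)$. The interval
$(D_0,2D_0]$ contributes
\[
 \ll\frac{N|\GG|\Delta Z}{\sigma_KD_0}
 \bigg(\Big(\frac\ell\Delta\Big)^{1/4}+\frac1{Q_0}\bigg)
 \ll NB\ell^2Z\Big(\Delta^{-1/4}+\frac1{Q_0}\Big).
\]
Altogether $\Sigma\ll NB\ell^3(Z^{-1}+Z\Delta^{-1/4}+ZQ_0^{-1})$. The choice of
$j$ gives $\Delta^{1/4}\gg Z^2$, and \eqref{eq:goal} follows.\qed

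\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}

We prove the two theorems together. In the first, $\psi(x)=\alpha x$, $\kappa=1$
and $A$ is an absolute constant. Since $R\le N^{d/2}$, we may replace $R$ by
$\min\{R,N\}$. Put $\ell=\log R$, and let $I$ be an integer that is large in terms
of $A$, $\kappa$ and $\eps$. We may assume that $\ell$ is large and that
\begin{equation}\label{eq:wlog}
 \Theta_h\le\ell^{1/(2I)}.
\end{equation}
Indeed, \eqref{eq:main} with $C=2I$ is otherwise trivial. As for
\eqref{eq:general}, it follows from Proposition~\ref{prop:sieve} unless
$\ell\ge L^{\eps/(2\kappa)}$, and in that case \eqref{eq:wlog} holds for large
$N$. It now suffices to bound the sum by
\begin{equation}\label{eq:target}
 NL^{2\kappa-2}\ell^{-\kappa+O_{A,\kappa}(1/I)}.
\end{equation}

Put $\eta=1/(4I)$. Let $J$ be large in terms of $A$, $\kappa$ and $\eps$, and let
$j$ be as in Theorem~\ref{thm:quad}. Put $y_i=\exp(\ell^{i/I}/4)$, so that
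$y_I=R^{1/4}$. For $1\le i<I$, let $\PP_i$ be the set of primes in
$(y_i,y_{i+1}]$ not dividing $h$, and let $\omega_i(n)$ be the number of primes
of $\PP_i$ that divide $n$. Mertens' theorem and \eqref{eq:wlog} give
$\sum_{p\in\PP_i}1/p\ge1$.

The \emph{type} of an integer $n\ne0$ is the vector
$(\min\{\omega_i(n),j\})_{1\le i<I}$. There are $O(1)$ types, so we may fix the
types of $n$ and $n+h$. For the type of $n$ we define the following indices, when
they exist:
\begin{itemize}
\item $i_1$ is the least $i$ with $\omega_i(n)\ge j$;
\item $i_2$ is the least $i\ge i_1+2$ with $\omega_i(n)\ge1$;
\item $i_3$ is the greatest $i$ with $\omega_i(n)\ge1$.
\end{itemize}
Let $i_1',i_2',i_3'$ be the corresponding indices for $n+h$.

\emph{Case 1: $i_2$ and $i_3'$ exist and $2i_2+3\le i_3'$.} Take $\QQ=\PP_{i_1}$,
$\PP=\PP_{i_2}$ and $\MM=\PP_{i_3'}$, with $Q=y_{i_1+1}$, $P=y_{i_2+1}$ and
$W=y_{i_3'}$. The hypotheses of Theorem~\ref{thm:quad} are satisfied. We use the
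weights of Ramar\'e's identity. Put $a_1(m)=g(m)$, $a_3(b)=f(b)$ and
\[
 a_2(u)=\frac{g(u)}{\omega_{i_3'}(u)+1},\qquad
 a_4(r)=\frac{f(r)}{\binom{\omega_{i_1}(r)+j}j(\omega_{i_2}(r)+1)}.
\]
Here $a_4$ is restricted to those $r$ whose counts $\omega_i(r)$ give the type of
$n$ once $j$ is added at $i_1$ and $1$ at $i_2$. Likewise $a_2$ is restricted to
those $u$ whose counts give the type of $n+h$ once $1$ is added at $i_3'$.

Suppose that neither $n$ nor $n+h$ is divisible by the square of a prime
exceeding $y_1$. Then
\begin{equation}\label{eq:ramare}
 \sum_{\substack{br=n\\b\in\mathcal S}}a_3(b)a_4(r)
 \sum_{\substack{mu=n+h\\m\in\MM}}a_1(m)a_2(u)
\end{equation}
equals $f(n)g(n+h)$ if $n$ and $n+h$ have the fixed types, and equals $0$
otherwise. Apart from $n=-h$, which contributes nothing, this excludes $O(N/y_1)$
integers $n\le N$. Multiplying \eqref{eq:ramare} by $\e(\psi(n))$ and summing over
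$n\le N$ gives a sum of the shape \eqref{eq:quad}, with phase $\psi(x-h)$ and
$\mathcal I=[1+h,N+h]$.

If $f,g\in\mathcal B_1$, then \eqref{eq:ramare} has modulus at most $1$ for every
$n$, and Theorem~\ref{thm:quad} shows that this pair of types contributes
$O(N/\ell)$.

In the setting of Theorem~\ref{thm:general}, \eqref{eq:ramare} is bounded by
$(\tau(n)\tau(n+h))^{2A}$, and each fixed moment of this function is
$O(NL^{O_A(1)})$. By the Cauchy--Schwarz inequality, the excluded $n$ contribute
$O(NL^{-2})$. With the same error we may discard all $r$ and $u$ having more than
$L^{C_0}$ divisors, where $C_0$ depends only on $A$. Theorem~\ref{thm:quad} bounds
what remains by $O(NL^{2AC_0}\ell^{-J})$. This is $O(NL^{-2})$ for large $J$,
since $\ell\ge L^{\eps/(2\kappa)}$. In both settings the contribution is within
\eqref{eq:target}.

\emph{Case 2: $i_2'$ and $i_3$ exist and $2i_2'+3\le i_3$.} We argue in the same
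way, writing $n=mu$ and $n+h=br$ and applying Theorem~\ref{thm:quad} with $-h$ in
place of $h$.

\emph{Case 3: all other pairs of types.} Call an index $1\le i<I$ \emph{poor} for
$n$ if $\omega_i(n)<j$. Let $s$ and $s'$ be the numbers of poor indices for $n$
and $n+h$. We claim that
\begin{equation}\label{eq:poor}
 s+s'\ge I-10.
\end{equation}
If $i_2$ does not exist, then $s\ge I-3$, and similarly for $i_2'$. If both exist,
so do $i_3$ and $i_3'$. Every index outside $\{i_1,i_1+1\}\cup[i_2,i_3]$ is poor
for $n$, so $s\ge I-4-i_3+i_2$, and likewise $s'\ge I-4-i_3'+i_2'$. As Cases~1
and~2 do not apply, $i_2\ge i_3'/2-1$ and $i_2'\ge i_3/2-1$. Hence
$s+s'\ge2I-10-(i_3+i_3')/2$, which proves \eqref{eq:poor}.

Define the multiplicative function
\[
 F_1(n)=|f(n)|\prod_iI^{-\omega_i(n)},
\]
where $i$ runs over the poor indices of the first type. For $n$ of that type,
$|f(n)|\le I^{jI}F_1(n)$. Applying \eqref{eq:class} to each of the intervals into
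which the points $y_i$ divide $[2,N]$, we find that
\[
 \sum_{p\le N}\frac{F_1(p)}p
 \le\kappa\log L-\frac{\kappa(s-1)}I\log\ell+2^A\log\Theta_h+O(1).
\]
Define $F_2$ in the same way from $g$ and the second type. By
Proposition~\ref{prop:sieve} and \eqref{eq:poor}, this pair of types contributes
\[
 \ll\Theta_h^{O_A(1)}NL^{2\kappa-2}\ell^{-\kappa(I-12)/I}.
\]
In view of \eqref{eq:wlog} this is within \eqref{eq:target}, and both theorems are
proved.\qed

\subsection{Two applications}\label{sec:apps}

In the next two statements, $\psi$ is a fixed nonconstant real polynomial whose
leading coefficient is irrational and not a Liouville number.

\begin{corollary}
Fix $h\ge1$. As $n$ runs over the positive integers for which $n$ and $n+h$ are
both sums of two squares, $\psi(n)$ is uniformly distributed modulo $1$.
\end{corollary}

\begin{proof}
Hooley \cite{Hoo} showed that there are $\gg_hN/L$ such $n\le N$ when $N$ is
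large. The indicator function of the sums of two squares lies in $\DD_{A,1/2}$ for
some $A$. Theorem~\ref{thm:general}, applied to each nonzero integer multiple of
$\psi$, bounds the corresponding Weyl sum by $O(NL^{-3/2+\eps})$. Weyl's criterion
completes the proof.
\end{proof}

\begin{corollary}
Let $\pi$ and $\pi'$ be fixed unitary cuspidal representations of $GL(m)$ and
$GL(m')$ over $\mathbb Q$ that satisfy the Ramanujan conjecture at the finite
places. Then, uniformly for $1\le h\le N$,
\[
 \sum_{n\le N}\lambda_\pi(n)\lambda_{\pi'}(n+h)\e(\psi(n))\ll\frac N{L^{1-\eps}}.
\]
\end{corollary}

\begin{proof}
We have $|\lambda_\pi(n)|\le\tau(n)^m$. The simple pole of
$L(s,\pi\times\widetilde\pi)$ at $s=1$ then gives
$\sum_{p\le z}|\lambda_\pi(p)|^2/p=\log\log z+O(1)$. Since
$2|\lambda_\pi(p)|\le1+|\lambda_\pi(p)|^2$, it follows that
$\lambda_\pi\in\DD_{A,1}$ for some $A$. The same holds for $\pi'$, and
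Theorem~\ref{thm:general} applies.
\end{proof}

\section{Sharpness}\label{sec:sharp}

\subsection{The exponent of $\log N$}

We adapt the example in \cite[Section~7]{MV}. Let $\kappa\ge1$ and let $\psi$ be
arbitrary. Put $f(p)=\e(-\psi(p))$ for $N/2<p\le N$, and let $f$ vanish at all
other prime powers. Let $g(n)=\kappa^{\omega(n)}$, where $\omega(n)$ is the number
of distinct prime factors of $n$. Both functions lie in $\DD_{A,\kappa}$ for a
suitable $A=A(\kappa)$, and in $\mathcal B_1$ when $\kappa=1$. The sum in
\eqref{eq:general} with $h=1$ differs by $O(1)$ from
\[
 \sum_{N/2<p\le N}\kappa^{\omega(p+1)}
 \ge\sum_{s\le N^{1/3}}\mu^2(s)(\kappa-1)^{\omega(s)}
 \sum_{\substack{N/2<p\le N\\p\equiv-1\ (\mathrm{mod}\ s)}}1
 \gg NL^{\kappa-2}.
\]
The last step uses the Bombieri--Vinogradov theorem, or just the prime number
theorem if $\kappa=1$. So for no phase can the exponent $\kappa-2$ be lowered. In
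particular, the exponent $1$ in Theorem~\ref{thm:main} cannot be raised.

\subsection{The dependence on $R$}

Let $p\ge5$ and $q=p^3$. The map $1+u\mapsto u-u^2/2$ is a homomorphism from the
multiplicative group of the classes $1+u\bmod q$ with $p\mid u$ to $\Z/q\Z$. Hence
there is a character $\chi$ modulo $q$ with $\chi(1+u)=\e((u-u^2/2)/q)$ whenever
$p\mid u$; here $1/2$ is the inverse of $2$ modulo $q$. Consider
\[
 \sum_{n\bmod q}\chi(n)\,\overline\chi^{\,4}(n+1)\,\e(n/q).
\]
Replacing $n$ by $n+p^2z$ multiplies a nonzero term by $\e(zt/p)$, where
\[
 t\equiv\frac1n-\frac4{n+1}+1=\frac{(n-1)^2}{n(n+1)}\pmod p.
\]
So the terms with $n\not\equiv1\pmod p$ cancel. The $p^2$ terms $n=1+u$ with
$p\mid u$ are all equal, because $(u-u^2/2)-4(u/2-u^2/8)+u=0$. Therefore, for
every multiple $N$ of $q$,
\[
 \bigg|\sum_{n\le N}\chi(n)\,\overline\chi^{\,4}(n+1)\,\e(n/q)\bigg|=\frac N{q^{1/3}}.
\]
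Taking $R=q$ and $L\ge q$, and letting $p\to\infty$, we see that the two-point
analogue of \eqref{eq:one} is false.

\section{Conclusion and future work}\label{sec:end}

For irrational frequencies that are not Liouville numbers, the largest possible
size of $\sum_{n\le N}f(n)g(n+1)\e(n\alpha)$ with $f,g\in\mathcal B_1$ is
$NL^{-1+o(1)}$, just as for a single function.

Three questions are left open. The first is whether $L^\eps$ can be removed. Our
exceptional set already has density about $1/L$, so this would seem to require a
weaker condition than \eqref{eq:ranges}. The second is whether a power of $R$ can
be saved when $R$ is a power of $L$. The shear gives too little cancellation in
that range, and by Section~\ref{sec:sharp} the exponent could not exceed $1/3$.
The third is to find the optimal power of $L$ for products of three or more
shifted functions, where the Cauchy--Schwarz inequality no longer leads to a
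graph.

\end{document}
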